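\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\AP}{AP}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\freq}{freq}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

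\title{Spectral gaps for band-limited almost periodic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a generic almost periodic potential on the real line with a
prescribed dense frequency module has Cantor spectrum, and that all its gaps
allowed by gap labelling are open. This remains true if the frequencies are
confined to an arbitrarily short interval around zero. We also determine the
finite-dimensional minimal flows over which Cantor spectrum is generic.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a real almost periodic function on $\R$ and let
$H_V=-d^2/dx^2+V$. The \emph{frequencies} of $V$ are the numbers $m$ for which
$V(x)e^{-imx}$ has non-zero mean. Johnson and Moser \cite{JM} attach to every
energy $E$ a rotation number $\rho(E)$, the mean angular speed of the solutions
of $H_Vu=Eu$. The function $\rho$ is continuous and non-decreasing. It is locally
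constant exactly off the spectrum, and there $2\rho(E)$ lies in the group
generated by the frequencies. Thus the gaps of the spectrum are labelled by
positive elements of this group. If a dense set of labels occurs, then the
spectrum is a \emph{Cantor set}, by which we mean a closed nowhere dense set
without isolated points. Whether Cantor spectrum is generic for almost periodic
operators is a problem that goes back to Simon \cite{Si82}. Here and below a
property is \emph{generic} if it holds on a dense $G_\delta$-set.

\begin{definition}
For a subgroup $\Gamma\subseteq\R$ and $0<\Lambda\le\infty$, let
$\AP(\Gamma,\Lambda)$ be the Banach space, with the supremum norm, of all real
almost periodic functions whose frequencies lie in
$\Gamma\cap(-\Lambda,\Lambda)$.
\end{definition}

\begin{theorem}\label{thm:ap}
Let $\Gamma$ be a dense subgroup of $\R$ and let $0<\Lambda\le\infty$.
\begin{enumerate}
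\item\label{thm:ap:gaps} If $\Gamma$ is countable, then for generic
$V\in\AP(\Gamma,\Lambda)$ and every positive $m\in\Gamma$ the spectrum of $H_V$
has a gap on which $2\rho=m$.
\item\label{thm:ap:cantor} For generic $V\in\AP(\Gamma,\Lambda)$ the spectrum of
$H_V$ is a Cantor set.
\end{enumerate}
\end{theorem}

For $\Gamma=\R$ and $\Lambda=\infty$ this solves Simon's problem for operators on
the real line. The case $\Lambda<\infty$ is the main point. The potentials are
then entire functions of exponential type at most $\Lambda$. For the free
operator, first order perturbation theory opens the gap with label $m$ only by
means of a Fourier mode of frequency $m$, and no such mode is available once
$m\ge\Lambda$. Nevertheless all these gaps are open generically, however small
$\Lambda$ is.

Generic opening of gaps is classical for periodic potentials \cite{Si76}, and
generic Cantor spectrum is classical for limit-periodic ones \cite{Mo,AS}. For
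quasi-periodic potentials on $\R$, Eliasson \cite{El} treated Diophantine
frequencies and analytic sampling functions in the perturbative regime. Fabbri,
Johnson and Pavani \cite{FJP} obtained generic Cantor spectrum when the frequency
vector is allowed to vary as well. The closest earlier work is that of Avila,
Bochi and Damanik \cite{ABD09,ABD12} on operators on $\Z$. They prove that all gaps
are open for a generic continuous sampling function over a strictly ergodic
homeomorphism with a non-periodic finite-dimensional factor. Recently generic
Cantor spectrum on $\Z$ was established for analytic sampling functions of one
frequency \cite{LYZ,WX}.

For $\Lambda=\infty$ one could also approach Theorem~\ref{thm:ap} by applying the
results on cocycles in \cite{ABD12} to a cross section, although we have not
found this in the literature. That route uses perturbations supported in small
sets, which do not exist for $\Lambda<\infty$. We stress that the regularity in
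Theorem~\ref{thm:ap} is regularity in $x$. As functions on the hull our
potentials are only continuous, and we claim nothing about sampling functions
that are smooth on a torus.

We will work in the following more general situation.

\begin{convention}\label{conv}
Let
\begin{itemize}
\item $\Omega$ be a compact metric space;
\item $\phi$ be a continuous minimal flow on $\Omega$ without periodic orbits;
\item $\cP$ be the compact set of $\phi$-invariant probability measures;
\item $\cE$ be the closure in $C(\cP)$ of the functions
$\bar h\colon\mu\mapsto\int h\,d\mu$, where $h\in C(\Omega)$.
\end{itemize}
Inequalities between elements of $\cE$ are meant pointwise. The flow is
\emph{strictly ergodic} if $\cP$ is a point, and then $\cE=\R$.
\end{convention}

For a function $F$ on $\Omega$ we write $F_\omega(x)=F(\phi_x\omega)$. For
$f\in C(\Omega)=C(\Omega,\R)$ the spectrum $\Sigma_f$ of $-d^2/dx^2+f_\omega$ does
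not depend on $\omega$. The rotation number divided by $\pi$ is the integrated
density of states. It depends on an invariant measure, and we regard it as an
element $N_f(E)\in\cE$. For $E\notin\Sigma_f$ it belongs to a countable subgroup
$\cA\subseteq\cE$, the range of Schwartzman's asymptotic cycle \cite{Sch}. These
notions are reviewed in Section~\ref{sec:rotation}. We say that the gap with label
$\alpha\in\cA$, $\alpha>0$, is \emph{open} if $N_f(E)=\alpha$ for some
$E\notin\Sigma_f$.

\begin{definition}
For a function $F$ on $\R$ of at most polynomial growth, let $\freq(F)$ be the
support of its distributional Fourier transform. We call $f\in C(\Omega)$
\emph{$\Lambda$-limited} if there is $b<\Lambda$ with
$\freq(f_\omega)\subseteq[-b,b]$ for all $\omega$. Let
$\cB_\Lambda\subseteq C(\Omega)$ be the closure of the space of $\Lambda$-limited
functions.
\end{definition}

In particular $\cB_\infty=C(\Omega)$.

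\begin{theorem}\label{thm:gaps}
Let $\phi$ be strictly ergodic and let $0<\Lambda\le\infty$. For generic
$f\in\cB_\Lambda$ the gap with label $\alpha$ is open for every positive
$\alpha\in\cA$.
\end{theorem}

Bellissard asked whether Cantor spectrum is generic whenever gap labelling does
not exclude it, see \cite[Section~1.1]{ABD12}. For operators on $\Z$ it is shown
there that the answer is positive in the strictly ergodic setting described above
and can be negative otherwise. For flows we obtain an exact criterion.

\begin{theorem}\label{thm:criterion}
Suppose that $\Omega$ is finite-dimensional or that $\phi$ is strictly ergodic.
Let $0<\Lambda\le\infty$. The following are equivalent:
\begin{enumerate}
\item\label{crit:dense} $\cA$ is dense in $\cE$;
\item\label{crit:generic} $\Sigma_f$ is a Cantor set for generic $f\in\cB_\Lambda$;
\item\label{crit:some} $\Sigma_f$ is nowhere dense for a dense set of
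$f\in\cB_\Lambda$.
\end{enumerate}
\end{theorem}

As in \cite{ABD09,ABD12}, we first perturb the equation within the class of all
linear systems and then return to Schr\"odinger form. Both steps are carried out
by different methods here. They are the subjects of
Sections~\ref{sub:conj} and~\ref{sub:lines}.

\subsection{Band-limited conjugacy}\label{sub:conj}

Let $\fg=\mathfrak{sl}_2(\R)$ with the operator norm. A \emph{system} is an
element $A\in C(\Omega,\fg)$. Its fundamental solution $M^A_\omega$ is defined by
$(M^A_\omega)'=A_\omega M^A_\omega$ and $M^A_\omega(0)=I$. The equation
$-u''+f_\omega u=Eu$ for the vector $(u,u')^T$ is the system
\[
A_{f,E}=\begin{pmatrix}0&1\\ f-E&0\end{pmatrix}.
\]
A prime on a function on $\Omega$ denotes the derivative along the flow. We write
$C^1(\Omega,\fg)$ for the Banach space of continuous maps $Y\colon\Omega\to\fg$
for which $Y'$ exists and is continuous. If $Y\in C^1(\Omega,\fg)$, $B=\exp Y$ and
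$\tilde A=B'B^{-1}+BAB^{-1}$, we say that $Y$ \emph{conjugates} $A$ to $\tilde A$.
In this case
\begin{equation}\label{eq:conj}
M^{\tilde A}_\omega(x)=B(\phi_x\omega)\,M^A_\omega(x)\,B(\omega)^{-1}.
\end{equation}

\begin{theorem}\label{thm:conj}
Let $f$ be non-constant and $\Lambda$-limited, and let $E\in\R$. There are
$\epsilon_0>0$ and $C>0$ with the following property. For every system $A$ with
$\|A-A_{f,E}\|\le\epsilon_0$ there are $W\in\cB_\Lambda$ and
$Y\in C^1(\Omega,\fg)$ such that $Y$ conjugates $A_{f+W,E}$ to $A$ and
\[
\|W\|\le C\,\|A-A_{f,E}\|.
\]
\end{theorem}

So, up to conjugacy, an arbitrary small continuous perturbation of the system can
be achieved by a band-limited change of the potential. This replaces the
Projection Lemma of \cite{ABD12}. The proof occupies Sections~\ref{sec:low}
and~\ref{sec:conj}.

\subsection{Invariant line fields}\label{sub:lines}

A \emph{line field} is a continuous map $\vartheta\colon\Omega\to\R/\pi\Z$. We
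identify an angle $\theta$ with the line spanned by
$v(\theta)=(\sin\theta,\cos\theta)^T$. The line field is \emph{invariant} for $A$
if $M^A_\omega(x)$ maps $\vartheta(\omega)$ to $\vartheta(\phi_x\omega)$ for all
$\omega$ and $x$. Let $\Delta_\vartheta(\omega,x)$ be the increment over $[0,x]$
of a continuous real lift of $\vartheta_\omega$. The \emph{winding} of $\vartheta$
is the element
\[
w(\vartheta)\colon\mu\longmapsto\frac1\pi\int\Delta_\vartheta(\omega,1)\,d\mu(\omega)
\]
of $\cE$. By definition $\cA$ is the group of all windings. Homotopic line fields
differ by a continuous real function and so have the same winding. Hence $\cA$ is
countable.

\begin{theorem}\label{thm:lines}
Let $f\in C(\Omega)$, $E\in\R$, $\delta>0$ and $\alpha\in\cA$ satisfy
\[
N_f(E-\delta)<\alpha<N_f(E+\delta).
\]
Then there is a system $A$ with $\|A-A_{f,E}\|\le2\delta$ that has an invariant
line field of winding $\alpha$.
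\end{theorem}

This is proved in Section~\ref{sec:lines}, independently of
Sections~\ref{sec:low} and~\ref{sec:conj}. The line field is obtained as an
envelope of solutions. No towers are used, and this is why
Theorem~\ref{thm:gaps} needs no assumption on dimension.

\subsection{Opening the gaps}

We now deduce Theorems~\ref{thm:gaps} and~\ref{thm:ap} from these two results and
the standard material in Section~\ref{sec:rotation}. The proof of
Theorem~\ref{thm:criterion} is postponed to Section~\ref{sec:minimal}.

\begin{proof}[Proof of Theorem~\ref{thm:gaps}]
Fix a positive $\alpha\in\cA$. By Theorem~\ref{thm:johnson} the gap with label
$\alpha$ is open if and only if $N_f=\alpha$ on an interval of positive length. By
\eqref{eq:monotone} this is an open condition on $f$. As $\cA$ is countable, it
suffices to show that the condition is dense in $\cB_\Lambda$.

By Lemma~\ref{lem:nonconstant} we may start from a non-constant $\Lambda$-limited
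function $f$, and we may assume that its gap with label $\alpha$ is not open. The
function $N_f$ is continuous and non-decreasing, vanishes near $-\infty$ and tends
to $\infty$. So it takes the value $\alpha$ at exactly one point $E$. For every
$\delta>0$, Theorem~\ref{thm:lines} provides a system $A$ with
$\|A-A_{f,E}\|\le2\delta$ and an invariant line field $\vartheta$ of winding
$\alpha$.

Let $\kappa$ and $D$ be as in Lemma~\ref{lem:stretch}. Put $t=\delta$ if
$\bar\kappa\ge0$ and $t=-\delta$ otherwise. Then $\bar\kappa+t\neq0$. By strict
ergodicity $x^{-1}\int_0^x(\kappa_\omega+t)$ converges to this number uniformly in
$\omega$. By Lemma~\ref{lem:stretch} the system $\tilde A=A+tD$ is uniformly
hyperbolic and leaves $\vartheta$ invariant. Moreover
$\|\tilde A-A_{f,E}\|\le3\delta$.

For small $\delta$, Theorem~\ref{thm:conj} yields $W\in\cB_\Lambda$ with
$\|W\|\le3C\delta$ and $Y$ conjugating $A_{f+W,E}$ to $\tilde A$. By
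\eqref{eq:conj} the system $A_{f+W,E}$ is uniformly hyperbolic, so
$E\notin\Sigma_{f+W}$. It leaves invariant the line field $\exp(-Y)\vartheta$,
which is homotopic to $\vartheta$. Hence $N_{f+W}(E)=\alpha$ by
\eqref{eq:label}. Since $C$ does not depend on $\delta$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ap}]
(\ref{thm:ap:gaps}) Let $\Omega$ be the dual group of the discrete group $\Gamma$,
and let $\phi_x$ be translation by the character $m\mapsto e^{imx}$. This flow is
strictly ergodic. It has no periodic orbits because $\Gamma$ is dense.
Restriction to the orbit of the neutral element identifies $C(\Omega)$
isometrically with $\AP(\Gamma,\infty)$. It maps $\cB_\Lambda$ into the closed
subspace $\AP(\Gamma,\Lambda)$. The image is everything, because an almost
periodic function is a uniform limit of trigonometric polynomials whose
frequencies are among its own. For $m\in\Gamma$, half the argument of
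$\omega(m)$ is a line field of winding $m/2\pi$. Since $\rho=\pi N_f$, the claim
follows from Theorem~\ref{thm:gaps}.

(\ref{thm:ap:cantor}) If $\Gamma$ is countable, the spectra in
(\ref{thm:ap:gaps}) are nowhere dense. Indeed, on an interval contained in the
spectrum $2\rho$ is strictly increasing, so it takes a positive value in $\Gamma$
at an interior point, and the corresponding gap is not open. In general every
$V\in\AP(\Gamma,\Lambda)$ lies in $\AP(\Gamma_0,\Lambda)$ for a countable dense
subgroup $\Gamma_0\subseteq\Gamma$. So the potentials with nowhere dense spectrum
are dense. Adding small constants, we see that for each $E$ the open set of all
$V$ with $E\notin\operatorname{spec}(H_V)$ is dense. Intersect these sets over
rational $E$. Isolated points are excluded by Theorem~\ref{thm:johnson}.
\end{proof}

\section{Rotation numbers and hyperbolicity}\label{sec:rotation}

Convention~\ref{conv} is in force for the rest of the paper. This section fixes
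notation and collects known facts.

\subsection{Averages}

\begin{lemma}\label{lem:average}
Let $a\colon\Omega\times[0,\infty)\to\R$ be continuous, and suppose that
\[
|a(\omega,x+y)-a(\omega,x)-a(\phi_x\omega,y)|\le C
\]
for all $\omega$, $x$ and $y$.
\begin{enumerate}
\item\label{lem:average:limit} The limit
$\bar a(\mu)=\lim_{x\to\infty}x^{-1}\int a(\omega,x)\,d\mu$ exists for
$\mu\in\cP$, and $|\bar a(\mu)-T^{-1}\int a(\omega,T)\,d\mu|\le C/T$ for all
$T>0$. In particular $\bar a\in\cE$.
\item\label{lem:average:growth} If $\bar a>0$, then there are $c,L>0$ with
$a(\omega,x)\ge cx-L$ for all $\omega$ and $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{lem:average:limit}) The continuous function
$F(x)=\int a(\omega,x)\,d\mu$ is additive up to $C$. So the limit exists by
Fekete's lemma, and the estimate follows from $|F(nT)-nF(T)|\le nC$.

(\ref{lem:average:growth}) Choose $c>0$ with $\bar a\ge3c$ and $T$ with
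$C/T\le c/2$. Then $h=a(\cdot,T)/T$ satisfies $\bar h\ge5c/2$. Weak limits of
averages along longer and longer orbit segments are invariant measures. Hence
$\int_0^xh_\omega\ge2cx$ for all $\omega$ and all large $x$. Let
$n=\lfloor x/T\rfloor-1$. Cut $[0,x]$ at the points $t,t+T,\dots,t+nT$ and average
over $t\in[0,T]$. This gives
\[
a(\omega,x)\ge\int_0^{nT}h_\omega-nC-\mathrm{const}\ge\tfrac32cnT-\mathrm{const}
\]
for large $x$, with a constant independent of $\omega$ and $x$.
\end{proof}

\subsection{The integrated density of states}

Write a non-zero solution of the system $A_{f,E}$ as a positive multiple of
$v(\theta(x))$. Then
\begin{equation}\label{eq:pruefer}
\theta'=\cos^2\theta+(E-f_\omega)\sin^2\theta.
\end{equation}
Let $\Phi^E_\omega(x,y)\colon\R\to\R$ send the value at $x$ of a solution of
\eqref{eq:pruefer} to its value at $y$. This map is increasing and commutes with
translation by $\pi$. If $x\le y$, it is non-decreasing in $E-f$. Put
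$a^E(\omega,x)=\Phi^E_\omega(0,x)(0)$. For $x\le y$ and $\theta\in\R$ we get
\begin{equation}\label{eq:displacement}
\bigl|\Phi^E_\omega(x,y)(\theta)-\theta-a^E(\phi_x\omega,y-x)\bigr|\le\pi .
\end{equation}
So Lemma~\ref{lem:average} applies to $a^E$ with $C=\pi$, and we define
\[
N_f(E)=\overline{a^E}/\pi\in\cE .
\]
By the estimate in Lemma~\ref{lem:average}~(\ref{lem:average:limit}), the map
$(f,E)\mapsto N_f(E)$ from $C(\Omega)\times\R$ to $\cE$ is continuous. It is
non-decreasing in $E$, and
\begin{equation}\label{eq:monotone}
N_f(E-\|W\|)\le N_{f+W}(E)\le N_f(E+\|W\|).
\end{equation}
We have $N_0(E)=\sqrt{\max\{E,0\}}/\pi$. If $\vartheta$ is an invariant line field
for $A_{f,E}$, then its lifts along orbits solve \eqref{eq:pruefer}, and therefore
\begin{equation}\label{eq:label}
N_f(E)=w(\vartheta).
\end{equation}

\subsection{Uniform hyperbolicity}

A system $A$ is \emph{uniformly hyperbolic} if there are $c,\lambda>0$ with
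$\|M^A_\omega(x)\|\ge ce^{\lambda x}$ for all $\omega$ and all $x\ge0$. This is
equivalent to the existence of an exponential dichotomy, see \cite{Yo}. The
expanding directions then form an invariant line field.

\begin{theorem}[Johnson \cite{Jo}]\label{thm:johnson}
Let $f\in C(\Omega)$ and $\mu\in\cP$. The following are equivalent:
\begin{enumerate}
\item $E\notin\Sigma_f$;
\item $A_{f,E}$ is uniformly hyperbolic;
\item the function $N_f(\cdot)(\mu)$ is constant near $E$.
\end{enumerate}
\end{theorem}

In \cite{Jo} the measure is ergodic and has full support. Here full support is
automatic by minimality, and the case of a general $\mu$ follows by ergodic
decomposition. The theorem implies that $\Sigma_f$ has no isolated points.
Together with \eqref{eq:label} it shows that $N_f(E)\in\cA$ for
$E\notin\Sigma_f$.

\begin{lemma}\label{lem:stretch}
Let $\vartheta$ be an invariant line field for $A$. With $v=v(\vartheta(\omega))$,
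which is defined up to sign, put
\[
\kappa(\omega)=\langle A(\omega)v,v\rangle,\qquad D(\omega)=2vv^T-I .
\]
Then $D$ is a system with $\|D\|=1$. For every $t\in\R$ the line field
$\vartheta$ is invariant for $A+tD$, and
\[
\|M^{A+tD}_\omega(x)\,v\|=\exp\int_0^x(\kappa_\omega+t).
\]
If $|\int_0^x(\kappa_\omega+t)|\ge cx-L$ for some $c,L>0$ and all $\omega$ and
$x\ge0$, then $A+tD$ is uniformly hyperbolic.
\end{lemma}

\begin{proof}
The matrix $D(\omega)$ is the reflection fixing $v$. So if $U(x)$ is a solution for
$A$ that lies in the line field, then $e^{tx}U(x)$ is a solution for $A+tD$.
Moreover $(\log\|U\|)'=\kappa_\omega$. For the last claim note that
$\|M\|\ge\max\{\|Mv\|,\|Mv\|^{-1}\}$ for $M\in\SL_2(\R)$.
\end{proof}

\subsection{Band-limited functions}

Let $\cW_\Lambda$ be the space of real Schwartz functions $K$ on $\R$ for which
$\freq(K)$ is a compact subset of $(-\Lambda,\Lambda)$. For $K\in\cW_\Lambda$ and
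$h\in C(\Omega)$ the function
\[
(K*h)(\omega)=\int K(t)\,h(\phi_{-t}\omega)\,dt
\]
is $\Lambda$-limited and continuously differentiable along the flow. If
$\int K=1$, then $\overline{K*h}=\bar h$. Letting $K$ run through an approximate
identity shows that $\cB_\infty=C(\Omega)$.

\begin{lemma}\label{lem:nonconstant}
The non-constant $\Lambda$-limited functions are dense in $\cB_\Lambda$.
\end{lemma}

\begin{proof}
It is enough to find one such function. Fix $K\in\cW_\Lambda$ with $\int K=1$,
fix $\omega\in\Omega$, and suppose that $K*h$ is constant for every
$h\in C(\Omega)$. Then the measures $K(s-x)\,dx$, $s\in\R$, all have the same
image under $x\mapsto\phi_x\omega$. This map is injective, so $K$ is constant.
This contradicts $\int K=1$.
\end{proof}

\section{Solutions without low frequencies}\label{sec:low}

If $u_1$ and $u_2$ solve $u''=qu$, then $y=u_1u_2$ solves
\begin{equation}\label{eq:third}
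y'''=4qy'+2q'y .
\end{equation}
It is classical that these products govern the first order opening of gaps
\cite{Si76,MP}. In this section we show that they cannot be orthogonal to all
band-limited perturbations. The argument is related to Ince's theorem that the
gaps of Mathieu's equation do not close \cite{In}. Titchmarsh's convolution
theorem takes the place of the recursion for Fourier coefficients.

Call a function $\R\to\mathbb{C}$ \emph{moderate} if it is smooth and each of its
derivatives, including the function itself, has at most polynomial growth. The
Fourier transform of a product of moderate functions is, up to a constant, the
convolution of their Fourier transforms. If $F$ and $G$ are non-zero and moderate,
and $\freq(F)$ and $\freq(G)$ are bounded below, then
\begin{equation}\label{eq:titchmarsh}
\min\freq(FG)=\min\freq(F)+\min\freq(G).
\end{equation}
For compactly supported Fourier transforms this is the theorem of supports
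\cite[Theorem~4.3.3]{Ho}. The general case follows by cutting off the two Fourier
transforms far to the right, which does not change their convolution on a given
left half-line.

\begin{proposition}\label{prop:low}
Let $\Lambda<\infty$. Let $q$ be a bounded non-constant real function on $\R$
such that $\freq(q)$ is a compact subset of $(-\Lambda,\Lambda)$. Let $y$ be a
real moderate solution of \eqref{eq:third} with
$\freq(y)\cap(-\Lambda,\Lambda)=\emptyset$. Then $y=0$.
\end{proposition}

\begin{proof}
By Bernstein's inequality all derivatives of $q$ are bounded. Since $q$ is real,
$\freq(q)$ is symmetric. It is not contained in $\{0\}$, because a bounded
polynomial is constant. So $\min\freq(q)=-b$ and $\max\freq(q)=b$ with
$0<b<\Lambda$.

Let $\sigma$ be a smooth function that vanishes on $(-\infty,-\Lambda/2]$ and
equals $1$ on $[\Lambda/2,\infty)$. Let $k$ be the function with Fourier transform
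$\sigma(\xi)/(1+\xi^2)$. All derivatives of this quotient are integrable, so $k$
is bounded and decays faster than any power. Put $z=k*(y-y'')$. Then $z$ is
moderate, and its Fourier transform is $\sigma$ times that of $y$. Hence
\[
\freq(z)\subseteq[\Lambda,\infty),\qquad\freq(y-z)\subseteq(-\infty,-\Lambda].
\]
Write $\mathcal Dy=y'''-4qy'-2q'y$. The frequencies of $\mathcal Dz$ lie in
$[\Lambda-b,\infty)$ and those of $\mathcal D(y-z)$ lie in
$(-\infty,b-\Lambda]$. These sets are disjoint and $\mathcal Dy=0$. It follows that
$\mathcal Dz=0$.

Suppose that $y\ne0$. As $y$ is real, $\freq(y)$ is symmetric, and so $z\neq0$.
Let $\xi_0=\min\freq(z)\ge\Lambda$. The derivative of
$(z')^2-2zz''+4qz^2$ is $-2z\,\mathcal Dz=0$. Thus
\[
4qz^2=\mathrm{const}+2zz''-(z')^2 .
\]
The frequencies of the right hand side lie in $\{0\}\cup[2\xi_0,\infty)$. By
\eqref{eq:titchmarsh} the smallest frequency of the left hand side is
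$2\xi_0-b$. This is impossible, since $0<2\xi_0-b<2\xi_0$.
\end{proof}

\begin{remark}
The assumption that $q$ is non-constant is needed. For $q=-k^2$ with
$2k\ge\Lambda$ the function $y=\cos2kx$ is a counterexample.
\end{remark}

\section{Construction of the conjugacy}\label{sec:conj}

In this section we prove Theorem~\ref{thm:conj}. We fix a non-constant
$\Lambda$-limited function $f$ and $E\in\R$. If $\Lambda=\infty$, we replace it by
a finite number for which $f$ is still $\Lambda$-limited. We abbreviate
\[
A=A_{f,E},\qquad M_\omega=M^A_\omega,\qquad
Q=\begin{pmatrix}0&0\\1&0\end{pmatrix},
\]
so that $A_{f+W,E}=A+WQ$.

\subsection{The linearized equation on one orbit}

Let $X$ be the Banach space of continuous maps $R\colon\R\to\fg$ for which
$(1+x^2)R(x)$ tends to zero at infinity, with the norm
$\|R\|_X=\sup_x(1+x^2)\|R(x)\|$. For $\omega\in\Omega$ define
\[
L_\omega\colon C_c^\infty(\R,\fg)\times\cW_\Lambda\to X,\qquad
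L_\omega(Y,W)=Y'-[A_\omega,Y]+WQ .
\]

\begin{lemma}\label{lem:dense}
The image of $L_\omega$ is dense in $X$.
\end{lemma}

\begin{proof}
A continuous linear functional on $X$ has the form $R\mapsto\int\tr(R\,dm)$, where
$m$ is a $\fg$-valued measure with $\int(1+x^2)^{-1}d|m|<\infty$. Suppose that it
vanishes on the image of $L_\omega$. By the Hahn--Banach theorem it suffices to
show that $m=0$.

Testing against $L_\omega(Y,0)$ gives $m'=[A_\omega,m]$ in the sense of
distributions. So $m$ is a smooth function. Since $A_\omega$ is bounded,
Gronwall's inequality gives
\[
\|m(x)\|\le\mathrm{const}\int_x^{x+1}\|m\|=O(1+x^2).
\]
All derivatives of $A_\omega$ are bounded, so the differential equation shows that
the entries of $m$ are moderate. Write $q=f_\omega-E$ and
$m=\left(\begin{smallmatrix}a&y\\c&-a\end{smallmatrix}\right)$. The equation reads
\[
y'=-2a,\qquad a'=c-qy,\qquad c'=2qa .
\]
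Hence $y$ solves \eqref{eq:third}, and $y=0$ implies $m=0$.

Testing against $L_\omega(0,W)$ gives $\int yW=0$ for all $W\in\cW_\Lambda$. This
means that $\freq(y)$ does not meet $(-\Lambda,\Lambda)$. The orbit of $\omega$ is
dense, so $q$ is non-constant. Proposition~\ref{prop:low} shows that $y=0$.
\end{proof}

\subsection{The linearized equation on $\Omega$}

Consider the bounded linear operator
\[
\cL\colon C^1(\Omega,\fg)\times\cB_\Lambda\to C(\Omega,\fg),\qquad
\cL(Y,W)=Y'-[A,Y]+WQ .
\]

\begin{proposition}\label{prop:right-inverse}
The operator $\cL$ has a bounded linear right inverse.
\end{proposition}

\begin{proof}
Fix a basis $e_1,e_2,e_3$ of $\fg$. Write $P=\sum_iP_ie_i$ for
$P\in C(\Omega,\fg)$, and choose $c_0$ such that $\sum_i\|P_i\|\le c_0\|P\|$ for
all $P$. Suppose that $G=(G_{i,\omega})$ is a family of functions on $\R$, indexed
by $i\in\{1,2,3\}$ and $\omega\in\Omega$, that is continuous in $\omega$ and
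dominated by one integrable function. We define a continuous function $P\star G$ on
$\Omega$ by
\[
(P\star G)(\phi_x\omega)=\sum_i\int_\R P_i(\phi_p\omega)\,G_{i,\phi_p\omega}(x-p)\,dp .
\]
The right hand side depends only on the point $\phi_x\omega$. We will use this
construction twice.

Let $\chi\colon[0,\infty)\to\R$ be smooth, equal to $1$ near $0$ and equal to $0$
on $[1,\infty)$. For $x\ge0$ put
\[
G_{i,\omega}(x)=\chi(x)\,M_\omega(x)e_iM_\omega(x)^{-1},\qquad
R_{i,\omega}(x)=\chi'(x)\,M_\omega(x)e_iM_\omega(x)^{-1},
\]
and let both functions vanish for $x<0$. Then $G_{i,\omega}(0)=e_i$, and
$G_{i,\omega}'=[A_\omega,G_{i,\omega}]+R_{i,\omega}$ on $[0,\infty)$.
Differentiating the integral shows that $P\star G\in C^1(\Omega,\fg)$ and
\begin{equation}\label{eq:first}
\cL(P\star G,0)=P+P\star R .
\end{equation}
The maps $\omega\mapsto R_{i,\omega}$ are continuous with values in $X$.

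Put $\epsilon=1/(2\pi c_0)$. By Lemma~\ref{lem:dense}, for each $i$ and $\omega_0$
there is a pair $(Y,W)$ such that $\|R_{i,\omega}-L_\omega(Y,W)\|_X<\epsilon$ holds
for $\omega=\omega_0$. As $Y$ has compact support, the same inequality holds for
all $\omega$ near $\omega_0$. By compactness there are a finite partition of unity
$(\psi_j)$ on $\Omega$ and pairs
$(Y_{ij},W_{ij})\in C_c^\infty(\R,\fg)\times\cW_\Lambda$ such that
\[
Y_{i,\omega}=\sum_j\psi_j(\omega)Y_{ij},\qquad
W_{i,\omega}=\sum_j\psi_j(\omega)W_{ij}
\]
satisfy $\|R_{i,\omega}-H_{i,\omega}\|_X\le\epsilon$ for all $i$ and $\omega$,
where $H_{i,\omega}=L_\omega(Y_{i,\omega},W_{i,\omega})$.

The function $P\star W=\sum_{i,j}W_{ij}*(P_i\psi_j)$ is $\Lambda$-limited, and
$P\star Y$ lies in $C^1(\Omega,\fg)$. Because
$A_{\phi_p\omega}(x-p)=A(\phi_x\omega)$, differentiation under the integral gives
\begin{equation}\label{eq:second}
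\cL(P\star Y,P\star W)=P\star H .
\end{equation}
Define a bounded linear operator by $S_0P=(P\star G-P\star Y,\,-P\star W)$. From
\eqref{eq:first} and \eqref{eq:second} we obtain
\[
\|\cL S_0P-P\|=\|P\star(R-H)\|\le c_0\|P\|\int_\R\frac{\epsilon\,dx}{1+x^2}
=\frac12\|P\| .
\]
So $\cL S_0$ is invertible, and $S_0(\cL S_0)^{-1}$ is a right inverse of $\cL$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
Define $\mathcal F\colon C^1(\Omega,\fg)\times\cB_\Lambda\to C(\Omega,\fg)$ by
\[
\mathcal F(Y,W)=(\exp Y)'\exp(-Y)+\exp(Y)\,(A+WQ)\exp(-Y).
\]
Thus $Y$ conjugates $A_{f+W,E}$ to $\mathcal F(Y,W)$. The matrix-valued functions
that are continuously differentiable along the flow form a Banach algebra, so
$\mathcal F$ is smooth. We have $\mathcal F(0,0)=A$, and the derivative of
$\mathcal F$ at $(0,0)$ is $\cL$. Let $S$ be the right inverse from
Proposition~\ref{prop:right-inverse}. The derivative of $\mathcal F\circ S$ at $0$
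is the identity. By the inverse function theorem $\mathcal F\circ S$ has a
Lipschitz inverse near $A$. For a system $\tilde A$ near $A$, the pair
$(Y,W)=S(\mathcal F\circ S)^{-1}(\tilde A)$ has the required properties.
\end{proof}

\section{Construction of the line field}\label{sec:lines}

Here we prove Theorem~\ref{thm:lines}. The construction is a variant of Perron's
method and resembles the formulas of weak KAM theory. For a different approach to
the related problem of generic mode-locking see \cite{Zh}.

Let $f$, $E$, $\delta$ and $\alpha$ be as in the theorem, and choose a line field
$\vartheta_0$ of winding $\alpha$. We write $\Phi^\pm=\Phi^{E\pm\delta}$,
$a^\pm=a^{E\pm\delta}$ and $\Delta=\Delta_{\vartheta_0}$. By assumption
Lemma~\ref{lem:average}~(\ref{lem:average:growth}) applies to $\Delta-a^-$ and to
$a^+-\Delta$. So there are $c,L>0$ such that for all $\omega$ and $x\ge0$
\begin{equation}\label{eq:drift}
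a^-(\omega,x)+cx-L\le\Delta(\omega,x)\le a^+(\omega,x)-cx+L .
\end{equation}

\begin{lemma}\label{lem:envelope}
There is a line field $\vartheta_1$ of winding $\alpha$ such that for every
$\omega$, every continuous lift $\Theta$ of $(\vartheta_1)_\omega$ and all
$x\le y$
\begin{equation}\label{eq:sandwich}
\Phi^-_\omega(x,y)(\Theta(x))\le\Theta(y)\le\Phi^+_\omega(x,y)(\Theta(x)).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\omega$ and a continuous lift $\gamma$ of $(\vartheta_0)_\omega$. For
$p\in\R$ put
\[
\tau_p(x)=\begin{cases}
\Phi^-_\omega(p,x)(\gamma(p))&\text{for }x\ge p,\\
\Phi^+_\omega(p,x)(\gamma(p))&\text{for }x\le p .
\end{cases}
\]
For $x\ge p$ we get from \eqref{eq:displacement}
\[
\tau_p(x)-\gamma(x)\le\pi+a^-(\phi_p\omega,x-p)-\Delta(\phi_p\omega,x-p).
\]
For $x\le p$ we have $\gamma(p)=\Phi^+_\omega(x,p)(\tau_p(x))$, and hence
\[
\tau_p(x)-\gamma(x)\le\pi+\Delta(\phi_x\omega,p-x)-a^+(\phi_x\omega,p-x).
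\]
In both cases \eqref{eq:drift} gives $\tau_p(x)-\gamma(x)\le\pi+L-c|x-p|$. On the
other hand $\tau_x(x)=\gamma(x)$. So the supremum
\[
\Theta(x)=\sup_{p\in\R}\tau_p(x)
\]
is attained, and only values $p$ with $|p-x|\le(\pi+L)/c$ are relevant.

The difference $\tau_p(x)-\gamma(x)$ does not depend on the choice of the lift
$\gamma$. It is a continuous function of the pair $(\phi_x\omega,p-x)$. Taking the
maximum over a compact interval, we find $h\in C(\Omega)$ with
$\Theta(x)-\gamma(x)=h(\phi_x\omega)$ for all $\omega$ and $x$. Put
$\vartheta_1=\vartheta_0+h$. This line field has winding $\alpha$, and $\Theta$
lifts $(\vartheta_1)_\omega$.

The function $\tau_p$ solves \eqref{eq:pruefer} with energy $E+\delta$ to the left
of $p$ and with energy $E-\delta$ to the right of $p$. By comparison it satisfies
\eqref{eq:sandwich} in place of $\Theta$. The maps $\Phi^\pm_\omega(x,y)$ are
increasing, so \eqref{eq:sandwich} passes to the maximum over $p$.
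\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lines}]
Let $\vartheta_1$ and $\Theta$ be as in Lemma~\ref{lem:envelope}. For $\eta>0$ put
$\Theta_\eta(x)=\eta^{-1}\int_x^{x+\eta}\Theta$. The difference
$\Theta_\eta(x)-\Theta(x)$ is a continuous function of $\phi_x\omega$. So the
functions $\Theta_\eta$ are the lifts of a line field $\vartheta$ of winding
$\alpha$. Its derivative along the flow exists and is continuous, because
\[
\Theta_\eta'(x)=\bigl(\Theta(x+\eta)-\Theta(x)\bigr)/\eta .
\]
Let $F(\omega,\theta)=\cos^2\theta+(E-f(\omega))\sin^2\theta$. As $\eta\to0$ we
have, uniformly in $\omega$, $x$ and $\theta$,
\[
\Phi^\pm_\omega(x,x+\eta)(\theta)
=\theta+\eta\bigl(F(\phi_x\omega,\theta)\pm\delta\sin^2\theta\bigr)+o(\eta).
\]
Therefore \eqref{eq:sandwich} gives
$|\Theta_\eta'(x)-F(\phi_x\omega,\Theta(x))|\le\delta+o(1)$, and it also gives
$\Theta_\eta-\Theta=O(\eta)$. For small $\eta$ the continuous function
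\[
s(\omega)=\vartheta'(\omega)-F(\omega,\vartheta(\omega))
\]
thus satisfies $\|s\|\le2\delta$. Put
$A=A_{f,E}+s\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The angle
of a solution for $A$ satisfies
$\theta'=F(\phi_x\omega,\theta)+s(\phi_x\omega)$. By the choice of $s$ the
functions $\Theta_\eta$ solve this equation. So $\vartheta$ is invariant for $A$.
\end{proof}

\section{Minimal flows}\label{sec:minimal}

It remains to prove Theorem~\ref{thm:criterion}.

\subsection{Bounded systems}

If there are several invariant measures, the function $\bar\kappa$ in the proof of
Theorem~\ref{thm:gaps} may change sign. We avoid this by first passing to a
\emph{bounded} system, that is, one with
$\sup_{\omega,x}\|M^A_\omega(x)\|<\infty$.

For a homeomorphism $T$ of a compact space $Z$ and a continuous map
$C\colon Z\to\SL_2(\R)$, let $C^n(z)=C(T^{n-1}z)\cdots C(z)$. Call $C$ bounded if
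these products are uniformly bounded. Call it uniformly hyperbolic if their norms
grow exponentially, uniformly in $z$. We use the following part of
\cite[Theorem~5]{ABD12}, numbered as in the arXiv version.

\begin{theorem}[Avila--Bochi--Damanik]\label{thm:abd}
Let $T$ be a minimal homeomorphism of a finite-dimensional compact metric space
$Z$. Every continuous map $Z\to\SL_2(\R)$ that is not uniformly hyperbolic is a
uniform limit of bounded ones.
\end{theorem}

\begin{lemma}\label{lem:bounded}
Suppose that $\Omega$ is finite-dimensional and that $\cA$ contains an element
$\alpha>0$. Then every system $A$ that is not uniformly hyperbolic is a limit of
bounded systems.
\end{lemma}

\begin{proof}
We first recall Schwartzman's construction of a cross section. Let $\vartheta_0$
have winding $\alpha$. By Lemma~\ref{lem:average} there is $x_0>0$ with
$\Delta_{\vartheta_0}(\omega,x_0)>0$ for all $\omega$. The line field
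\[
\vartheta(\omega)=\vartheta_0(\omega)+\frac1{x_0}\int_0^{x_0}\Delta_{\vartheta_0}(\omega,t)\,dt
\]
has derivative $\Delta_{\vartheta_0}(\omega,x_0)/x_0>0$. So the compact set
$Z=\vartheta^{-1}(0)$ meets every orbit, and its first return time $r$ is
continuous and positive. The first return map $T$ is a minimal homeomorphism of
$Z$, and $Z$ is finite-dimensional.

Write $M_z=M^A_z$ and $C(z)=M_z(r(z))$. As $r$ is bounded above and below, $C$ is
not uniformly hyperbolic. By Theorem~\ref{thm:abd} there are arbitrarily small
$P\in C(Z,\fg)$ such that $C\exp P$ is bounded. Let $\beta\colon[0,1]\to[0,1]$ be
smooth, equal to $0$ near $0$ and equal to $1$ near $1$. For $z\in Z$ and
$0\le x\le r(z)$ put
\[
\tilde A(\phi_xz)=A(\phi_xz)+\frac{\beta'(x/r(z))}{r(z)}\,M_z(x)P(z)M_z(x)^{-1}.
\]
The second term vanishes near both ends of the interval, so $\tilde A$ is a
well-defined continuous system. It tends to $A$ as $P\to0$. For $0\le x\le r(z)$ we
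have $M^{\tilde A}_z(x)=M_z(x)\exp\bigl(\beta(x/r(z))P(z)\bigr)$. The return
matrices of $\tilde A$ are therefore $C\exp P$, and $\tilde A$ is bounded.
\end{proof}

\subsection{High energies}

\begin{lemma}\label{lem:high}
Let $f\in C(\Omega)$ be continuously differentiable along the flow. As
$k\to\infty$ we have in $\cE$
\[
\pi N_f(k^2)=k-\frac{\bar f}{2k}+O(k^{-2}).
\]
\end{lemma}

\begin{proof}
Let $u$ be a non-zero solution at energy $k^2$. Write $(ku,u')^T$ as a positive
multiple of $v(\psi)$. Then $\psi$ stays within bounded distance of the angle in
\eqref{eq:pruefer}, and
\[
\psi'=k-\frac{f_\omega}{k}\sin^2\psi
=k-\frac{f_\omega}{2k}+\frac{f_\omega}{2k}\cos2\psi .
\]
Since $(f_\omega\sin2\psi)'=2kf_\omega\cos2\psi+O(1)$, it follows that
\[
\psi(x)-\psi(0)=kx-\frac1{2k}\int_0^xf_\omega+O\bigl((1+x)k^{-2}\bigr)
\]
uniformly in $\omega$. Integrate against $\mu\in\cP$, divide by $x$ and let
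$x\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Clearly (\ref{crit:generic}) implies (\ref{crit:some}).

Assume (\ref{crit:some}), and let $\mathcal C$ be the closure of $\cA$ in $\cE$.
This is a closed subgroup. For a dense set of pairs $(f,E)\in\cB_\Lambda\times\R$
we have $E\notin\Sigma_f$ and thus $N_f(E)\in\cA$. By continuity
$N_f(E)\in\mathcal C$ for all pairs. Let $h\in C(\Omega)$, choose $K\in\cW_\Lambda$
with $\int K=1$, and put $f=2\pi K*h\in\cB_\Lambda$. For positive integers $n$,
Lemma~\ref{lem:high} gives
\[
n\bigl(N_0(n^2)-N_f(n^2)\bigr)\longrightarrow\bar f/2\pi=\bar h .
\]
So $\bar h\in\mathcal C$ for every $h$, which proves (\ref{crit:dense}).

Assume (\ref{crit:dense}). If $\phi$ is strictly ergodic, then
(\ref{crit:generic}) follows from Theorem~\ref{thm:gaps}, exactly as in the proof
of Theorem~\ref{thm:ap}. Now let $\Omega$ be finite-dimensional. For each $E$ the
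set of all $f\in\cB_\Lambda$ with $E\notin\Sigma_f$ is open. We show that it is
dense. Intersecting over rational $E$ then gives (\ref{crit:generic}).

Let $f$ be non-constant and $\Lambda$-limited with $E\in\Sigma_f$. Let
$\epsilon_0$ and $C$ be as in Theorem~\ref{thm:conj}, and let
$0<\epsilon<\epsilon_0/2$. By Lemma~\ref{lem:bounded}, Theorem~\ref{thm:conj} and
\eqref{eq:conj} there is $g\in\cB_\Lambda$ with $\|g-f\|\le\epsilon$ such that
$A_{g,E}$ is bounded. Let $K_0$ be a bound for the norms of its fundamental
solutions.

A bounded system is not uniformly hyperbolic. So Theorem~\ref{thm:johnson} shows
that $N_g(E-\delta)<N_g(E+\delta)$ for every $\delta>0$. These are continuous
functions on the compact set $\cP$. By (\ref{crit:dense}) some $\alpha\in\cA$ lies
strictly between them. Theorem~\ref{thm:lines} provides a system $A$ with
$\|A-A_{g,E}\|\le2\delta$ and an invariant line field. Variation of constants and
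Gronwall's inequality give
\[
\|M^A_\omega(x)\|\le K_0\,e^{2K_0^2\delta x}\qquad\text{for }x\ge0 .
\]
In the notation of Lemma~\ref{lem:stretch} this implies
$\int_0^x\kappa_\omega\ge-2K_0^2\delta x-\log K_0$. By that lemma
$\tilde A=A+3K_0^2\delta D$ is uniformly hyperbolic. For small $\delta$ we have
$\|\tilde A-A_{f,E}\|\le2\epsilon$. Applying Theorem~\ref{thm:conj} once more, we
find $W\in\cB_\Lambda$ with $\|W\|\le2C\epsilon$ such that $A_{f+W,E}$ is uniformly
hyperbolic. Thus $E\notin\Sigma_{f+W}$, and density follows from
Lemma~\ref{lem:nonconstant}.
\end{proof}

\begin{remark}
Theorem~\ref{thm:criterion} applies to the suspension of any minimal homeomorphism
of a Cantor set $Z$, whatever the number of its ergodic measures. Indeed, for
$n\in C(Z,\Z)$ the formula $\vartheta(\phi_xz)=\pi x\,n(z)$, $0\le x\le1$, defines
a line field. Its winding is $\nu\mapsto\int n\,d\nu$, where $\nu$ runs through the
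invariant probability measures on $Z$. Given a locally constant $h\colon Z\to\R$,
choose a non-empty clopen set $U$ whose return times are at least $L$. For
$z\in U$ let $n(z)$ be the integer part of the sum of $h$ over the orbit of $z$ up
to, but excluding, its first return, and let $n=0$ outside $U$. Then
$|\int n\,d\nu-\int h\,d\nu|\le\nu(U)\le1/L$ for all $\nu$. So $\cA$ is dense in
$\cE$, and Cantor spectrum is generic in every $\cB_\Lambda$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABD09} A.~Avila, J.~Bochi and D.~Damanik, \emph{Cantor spectrum for
Schr\"odinger operators with potentials arising from generalized skew-shifts},
Duke Math. J. 146 (2009), 253--280.

\bibitem{ABD12} A.~Avila, J.~Bochi and D.~Damanik, \emph{Opening gaps in the
spectrum of strictly ergodic Schr\"odinger operators}, J. Eur. Math. Soc. 14
(2012), 61--106; arXiv:0903.2281.

\bibitem{AS} J.~Avron and B.~Simon, \emph{Almost periodic Schr\"odinger
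operators I. Limit periodic potentials}, Comm. Math. Phys. 82 (1981), 101--120.

\bibitem{El} L.~H.~Eliasson, \emph{Floquet solutions for the 1-dimensional
quasi-periodic Schr\"odinger equation}, Comm. Math. Phys. 146 (1992), 447--482.

\bibitem{FJP} R.~Fabbri, R.~Johnson and R.~Pavani, \emph{On the nature of the
spectrum of the quasi-periodic Schr\"odinger operator}, Nonlinear Anal. Real World
Appl. 3 (2002), 37--59.

\bibitem{Ho} L.~H\"ormander, \emph{The analysis of linear partial differential
operators I}, second edition, Springer, 1990.

\bibitem{In} E.~L.~Ince, \emph{A proof of the impossibility of the coexistence of
two Mathieu functions}, Proc. Cambridge Philos. Soc. 21 (1922), 117--120.

\bibitem{Jo} R.~Johnson, \emph{Exponential dichotomy, rotation number, and linear
differential operators with bounded coefficients}, J. Differential Equations 61
(1986), 54--78.

\bibitem{JM} R.~Johnson and J.~Moser, \emph{The rotation number for almost
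periodic potentials}, Comm. Math. Phys. 84 (1982), 403--438.

\bibitem{LYZ} X.~Li, J.~You and Q.~Zhou, \emph{Cantor spectrum for typical
analytic one-frequency Schr\"odinger operators}, arXiv:2612.44493.

\bibitem{Mo} J.~Moser, \emph{An example of a Schr\"odinger equation with almost
periodic potential and nowhere dense spectrum}, Comment. Math. Helv. 56 (1981),
198--224.

\bibitem{MP} J.~Moser and J.~P\"oschel, \emph{An extension of a result by Dinaburg
and Sinai on quasi-periodic potentials}, Comment. Math. Helv. 59 (1984), 39--85.

\bibitem{Sch} S.~Schwartzman, \emph{Asymptotic cycles}, Ann. of Math. 66 (1957),
270--284.

\bibitem{Si76} B.~Simon, \emph{On the genericity of nonvanishing instability
intervals in Hill's equation}, Ann. Inst. H. Poincar\'e Sect. A 24 (1976), 91--93.

\bibitem{Si82} B.~Simon, \emph{Almost periodic Schr\"odinger operators: a review},
Adv. in Appl. Math. 3 (1982), 463--490.

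\bibitem{WX} Y.~Wang and J.~Xu, \emph{Genericity and prevalence of Cantor spectrum
for all irrational frequencies and nonzero couplings}, arXiv:2612.47988.

\bibitem{Yo} J.-C.~Yoccoz, \emph{Some questions and remarks about $\SL(2,\R)$
cocycles}, in: Modern dynamical systems and applications, Cambridge Univ. Press,
2004, 447--458.

\bibitem{Zh} Z.~Zhang, \emph{On topological genericity of the mode-locking
phenomenon}, Math. Ann. 376 (2020), 707--728.

\end{thebibliography}

\end{document}
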